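\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\Hn}{\mathcal{H}^n}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Constant anisotropic mean curvature]{Sets with constant anisotropic mean curvature for arbitrary convex integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any norm on $\R^{n+1}$, possibly crystalline. We prove that a set of finite perimeter and finite volume is critical for the surface energy of $F$ at fixed volume if and only if it is a finite union of equal Wulff shapes which meet in $\Hn$-null sets. This settles a conjecture of F.~Maggi for all norms. For Lipschitz domains we prove the same result for every convex integrand, even or not, and we extend to this setting the theorem of He, Li, Ma and Ge on higher order anisotropic mean curvatures.
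\end{abstract}

\maketitle

\section{Introduction}

By an \emph{integrand} we mean a convex, positively $1$-homogeneous function $F\colon\R^{n+1}\to\R$, $n\ge1$, which is positive away from the origin. Its \emph{Wulff shape} is the convex body
$$W=\{x\in\R^{n+1}\mid x\cdot p\le F(p)\ \text{for all } p\},$$
and its subdifferential is $\partial F(p)=\{z\in W\mid z\cdot p=F(p)\}$. Every convex body with the origin in its interior is a Wulff shape. The integrand is \emph{crystalline} if $W$ is a polytope. It is \emph{smooth elliptic} if it is smooth on $S^n$ and $D^2F+FI>0$ there, $D^2F$ being the Hessian on $S^n$.

Let $E\subset\R^{n+1}$ be a set of finite perimeter with $0<|E|<\infty$, reduced boundary $\partial^*E$ and outer unit normal $\nu$. Its surface energy is
$$P_F(E)=\int_{\partial^*E}F(\nu)\,\dif\Hn .$$
We say that $E$ is \emph{critical} if
$$\frac{\dif}{\dif t}\Big|_{t=0^+}P_F(f_t(E))\ge0$$
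for every smooth family of diffeomorphisms $f_t$, equal to the identity outside a fixed compact set, with $f_0=\mathrm{id}$ and $|f_t(E)|=|E|$. The derivative is one-sided because $F$ need not be differentiable.

When $F$ is smooth elliptic and $M=\partial E$ is smooth, the $r$-th anisotropic mean curvature $H^F_r$ is the normalized $r$-th elementary symmetric function of the eigenvalues of $\dif(\nabla F\circ\nu)$. In this case $E$ is critical exactly when $H^F_1$ is constant. The theorems of Alexandrov \cite{A}, Ros \cite{Ro} and Montiel--Ros \cite{MR} on round spheres have the following anisotropic form.

\begin{theorem}\label{HLMG}(He--Li--Ma--Ge \cite{HLMG})
Let $F$ be smooth elliptic and let $M$ be a smooth closed connected embedded hypersurface. If one of $H_1^F,\dots,H_n^F$ is constant, then $M$ bounds a translate of $\rho W$ for some $\rho>0$.
\end{theorem}

Maggi \cite{Ma2} conjectured that Wulff shapes are the only critical sets of finite perimeter, for every integrand. Morgan \cite{Mo} had treated closed curves in the plane, and Delgadino and Maggi \cite{DM} proved the conjecture for the area functional. For smooth norms the following is known.

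\begin{theorem}\label{DKS}(De Rosa--Kolasi\'nski--Santilli \cite{DKS})
Let $F$ be an elliptic norm of class $C^{2,\alpha}$. If $E$ is critical and $\Hn(\overline{\partial^*E}\setminus\partial^*E)=0$, then $E$ is a finite union of disjoint open Wulff shapes of equal radii.
\end{theorem}

The hypothesis on $\partial^*E$ can now be removed by the anisotropic Michael--Simon inequality of Firester and Tsiamis \cite{FT}; see also \cite{DGPR}. Hug and Santilli \cite{HS} treated higher order curvatures of non-smooth sets, again for elliptic norms of class $C^2$.

For general integrands in dimension $n+1\ge3$, the known results concern limits. Delgadino, Maggi, Mihaila and Neumayer \cite{DMMN} and Santilli \cite{Sa} showed that suitable sequences of almost critical sets for smooth elliptic integrands $F_j\to F$ converge to unions of Wulff shapes. These results do not apply to a given critical set of $F$, and \cite{DMMN} leaves open whether even a critical Lipschitz domain is such a limit.

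Our main result needs neither smoothness nor ellipticity.

\begin{theorem}\label{main}
Let $F$ be an integrand and let $E$ be a set of finite perimeter with $0<|E|<\infty$. Assume one of the following:
\begin{itemize}
\item[(A)] $W$ has a centre of symmetry, for example $F$ is a norm;
\item[(B)] $E$ is a bounded open set with Lipschitz boundary.
\end{itemize}
Then $E$ is critical if and only if, up to a null set,
\begin{equation}\label{union}
E=\bigcup_{i=1}^N(y_i+\rho W),\qquad \Hn\big((y_i+\rho W)\cap(y_j+\rho W)\big)=0\quad(i\ne j),
\end{equation}
for some $\rho>0$ and finitely many points $y_1,\dots,y_N$.
\end{theorem}

Higher order curvatures can be defined for any integrand through Lipschitz Cahn--Hoffman fields (cf.\ \cite{BNP}). Let $M$ be a Lipschitz boundary and let $z\colon M\to\R^{n+1}$ be Lipschitz, with $z\in\partial F(\nu)$ almost everywhere. For almost every $x$ the function $\nu(x)\cdot z$ on $M$ is maximal at $x$, so $\dif z$ maps $T_xM$ into itself. We define $H^F_r$ by $\det(I+t\,\dif z)=\sum_r\binom nr H^F_rt^r$.

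\begin{theorem}\label{higher}
Let $F$ be any integrand, let $\Omega$ be a bounded connected open set with Lipschitz boundary $M$, and let $z$ be as above. Fix $1\le r\le n$. Suppose that, almost everywhere on $M$, the eigenvalues of $\dif z$ are real, $H^F_1,\dots,H^F_{r-1}\ge0$, and $H^F_r$ equals a positive constant. Then $\overline\Omega$ is a translate of $\rho W$, where $\rho=(H^F_r)^{-1/r}$.
\end{theorem}

\begin{remark}
Theorem \ref{higher} contains Theorem \ref{HLMG}, and shows that there it suffices to assume $F\in C^2(S^n)$, $D^2F+FI\ge0$ and $M\in C^2$. Indeed, for $z=\nabla F\circ\nu$ the eigenvalues of $\dif z$ are real. They are nonnegative on the set where $M$ meets the boundary of its convex hull, and $z$ maps this set onto $\partial W$. By the area formula they are all positive at some point. If $H^F_r$ is constant, G{\aa}rding's theorem \cite{G} and the connectedness of $M$ give the sign conditions.
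\end{remark}

\begin{remark}
Case (A) is Maggi's conjecture for norms, and case (B) is the conjecture for Lipschitz domains. We do not settle the remaining case, in which $W$ has no centre of symmetry and $E$ is not a Lipschitz domain.
\end{remark}

The usual maximum principle for varifolds \cite{SW} differentiates the field $\nabla F(\nu)$ of a smooth barrier, which is impossible for general $F$. In Section 3 we replace it by an inequality for a mollification of the surface energy. Under (A), this inequality is obtained by testing the first variation only with fields of constant direction. In Section 4 we use it to approximate $E$ from inside by sets whose mean curvature, for a nearby smooth elliptic integrand, has an almost optimal lower bound. In Section 5 we apply to these sets the method of Montiel and Ros \cite{MR}, in the anisotropic form of \cite{HLMG}. That last step is close in spirit to \cite{DM,DKS,Sa}.

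\section{Preliminaries}

We use the theory of sets of finite perimeter as in \cite{Ma}, and write $\mu$ for the restriction of $\Hn$ to $\partial^*E$. For a vector field $X$ put $LX=(\Div X)\nu-(DX)^T\nu$.

\begin{definition}
A function $H\in L^\infty(\mu)$ is an \emph{anisotropic mean curvature} of $E$ if there is a Borel field $z$, with $z\in\partial F(\nu)$ $\mu$-almost everywhere, such that
\begin{equation}\label{fv}
\int z\cdot LX\,\dif\mu=\int\big(F(\nu)\Div X-\nu\cdot DX\,z\big)\dif\mu=\int H\,X\cdot\nu\,\dif\mu
\end{equation}
for all $X\in C^1_c(\R^{n+1};\R^{n+1})$.
\end{definition}

\begin{lemma}\label{crit}
The set $E$ is critical if and only if some constant $\lambda$ is an anisotropic mean curvature of $E$. In that case $nP_F(E)=(n+1)\lambda|E|$.
\end{lemma}

\begin{proof}
Let $f_t$ have initial velocity $X$. Then $P_F(f_t(E))=\int F(\mathrm{cof}(Df_t)\nu)\,\dif\mu$, and $\mathrm{cof}(Df_t)\nu=\nu+tLX+O(t^2)$. So the right derivative at $t=0$ is $q(LX)$, where
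$$q(Y)=\int F'(\nu;Y)\,\dif\mu$$
and $F'$ is the directional derivative. The velocities of volume preserving families are exactly the fields $X\in C_c^\infty$ with $\int X\cdot\nu\,\dif\mu=0$.

If \eqref{fv} holds with $H=\lambda$, then $q(LX)\ge\int z\cdot LX\,\dif\mu=0$ for these fields, so $E$ is critical.

Conversely, let $E$ be critical. The functional $q$ is sublinear and continuous on $L^1(\mu;\R^{n+1})$, and it is nonnegative on the subspace $\{LX\mid\int X\cdot\nu\,\dif\mu=0\}$. By the Hahn--Banach theorem there is a linear functional $Y\mapsto\int z\cdot Y\,\dif\mu$ which is dominated by $q$ and vanishes on this subspace. The first property gives $z\in\partial F(\nu)$ almost everywhere. The second gives \eqref{fv} with a constant $H=\lambda$.

For the last assertion take $X=\chi(x/R)x$, where $\chi$ is a cut-off function equal to $1$ near $0$, and let $R\to\infty$.
\end{proof}

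Suppose that $W=W_0+b$ with $W_0=-W_0$. Then $F(p)=F_0(p)+b\cdot p$ for a norm $F_0$, and $P_F=P_{F_0}$. The field $b\Div X-DX\,b$ is divergence free, so $\int b\cdot LX\,\dif\mu=0$, and \eqref{fv} holds for $F_0$ with $z-b$ in place of $z$. Hence \emph{under (A) we may assume that $F$ is even}.

We need two results from the literature.

\begin{theorem}\label{MS}(De Philippis--Gennaioli--Pigati--Rindler \cite[Theorem 1.1]{DGPR})
Let $\mathcal K$ be a compact convex set of $(n+1)\times(n+1)$ matrices, all of rank at least $n$. Let $S$ be a Borel set with $\Hn(S)<\infty$, let $\sigma=\theta\Hn|_S$ be a finite positive measure, and let $A\colon S\to\mathcal K$ be Borel. If the row-wise divergence of $A\sigma$ is a finite measure, then
$$\sigma(\R^{n+1})\le C(\mathcal K)\,\Hn(S)^{1/n}\,|\Div(A\sigma)|(\R^{n+1}).$$
\end{theorem}

\begin{theorem}\label{Sch}(Schmidt \cite{Sc})
Let $\Omega$ be a bounded open set whose Euclidean perimeter is finite and equal to $\Hn(\partial\Omega)$. For each $\tau>0$ there is a smooth open set $\Omega'\Subset\Omega$ which contains $\{y\in\Omega\mid\dist(y,\partial\Omega)>\tau\}$ and satisfies $\Hn(\partial\Omega')\le\Hn(\partial\Omega)+\tau$.
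\end{theorem}

By Reshetnyak's continuity theorem, $P_F(\Omega')\to P_F(\Omega)$ as $\tau\to0$.

\begin{lemma}\label{dens}
Let $F$ be even and let $E$ have an anisotropic mean curvature $H$. Then $E$ agrees up to a null set with a bounded open set $\Omega$ such that $\partial\Omega=\spt\mu$, $\Hn(\partial\Omega\setminus\partial^*\Omega)=0$, and, for some $c>0$,
\begin{equation}\label{lower}
\mu(B_r(x))\ge c\,r^n\qquad(x\in\partial\Omega,\ 0<r\le1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the convex hull of the compact set $\{I-p\otimes z\mid F(p)=1,\ z\in\partial F(p)\}$. Consider $A=I-\sum t_i\,p_i\otimes z_i\in\mathcal K$, with $t_i>0$ and $\sum t_i=1$. If $Av=0$, then
$$F(v)\le\sum t_i|z_i\cdot v|\le F(v),$$
so $|z_1\cdot v|=F(v)$. Thus $\ker A\cap z_1^\perp=\{0\}$, and $A$ has rank at least $n$.

By \eqref{fv}, the field $A=I-\nu\otimes z/F(\nu)$ satisfies $\Div(AF(\nu)\mu)=-H\nu\mu$. Fix $x\in\spt\mu$ and put $V(r)=\mu(B_r(x))$. Apply Theorem \ref{MS} to $\sigma=\chi F(\nu)\mu$, where $\chi$ runs through radial cut-off functions tending to $1_{B_r(x)}$. This gives
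$$V\le CV^{1/n}\big(V'+\|H\|_\infty V\big)\quad\text{for almost every } r.$$
So $(V^{1/n})'$ is bounded below by a positive constant as long as $V$ is below a fixed threshold. This proves \eqref{lower} for $x\in\spt\mu$.

Since $\mu$ is finite, $\spt\mu$ is compact. Since $\mu$ has $n$-density zero at $\Hn$-almost every point outside $\partial^*E$, we get $\Hn(\spt\mu\setminus\partial^*E)=0$. The function $1_E$ is constant almost everywhere on each component of $\R^{n+1}\setminus\spt\mu$. We take for $\Omega$ the union of the components on which it equals $1$.
\end{proof}

\begin{lemma}\label{inward}
Let $g$ be a bounded Borel function, and let the bounded set $G$ minimize $P_F(G)-\int_Gg$ among its own subsets. Then for every Lipschitz function $\psi\ge0$,
\begin{equation}\label{inw}
\int_{\partial^*G}\psi F(\nu_G)\,\dif\Hn\le\int_G\big(F(\nabla\psi)+g\psi\big)\dif y.
\end{equation}
\end{lemma}

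\begin{proof}
For almost every $s>0$, comparison with $G\cap\{\psi\le s\}$ gives
$$\int_{\partial^*G\cap\{\psi>s\}}F(\nu_G)\,\dif\Hn\le\int_{G\cap\{\psi=s\}}F\Big(\frac{\nabla\psi}{|\nabla\psi|}\Big)\dif\Hn+\int_{G\cap\{\psi>s\}}g\,\dif y.$$
Integrate in $s$ and use the coarea formula.
\end{proof}

We also recall the standard density estimates for such sets. Their proof, as in \cite[Theorem 21.11]{Ma}, uses only upper and lower bounds for $F$ on $S^n$ and a bound for $|g|$, and the constants depend only on these bounds and on $n$. If $x$ lies in the support of $1_G$, then
\begin{equation}\label{voldens}
|G\cap B_r(x)|\ge c\,r^{n+1}\qquad(r\le r_0).
\end{equation}
Suppose moreover that $G$ is minimizing for all perturbations in a neighbourhood of this support. Then $G$ has an open representative $U$ such that $U$ and its complement have positive lower density at every point of $\partial U$, and $\Hn(\partial U\setminus\partial^*U)=0$.

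\section{Collar functions}

For a bounded open set $\Omega$ we write $d(y)=\dist(y,\R^{n+1}\setminus\Omega)$. The following notion is a weak form of the inequality $H\ge n$.

\begin{definition}\label{collar}
We say that $\Omega$ \emph{admits collar functions} if there are $\delta\in(0,\frac12]$ and $\Lambda\ge1$ with the following property. For each sufficiently small $R>0$ there are a function $m=m_R\in C^1(\R^{n+1})$, $m\ge0$, and a Borel function $e=e_R$ on $\Omega$ such that:
\begin{itemize}
\item[(i)] within $\Omega$ we have $\{m>0\}=\{d<R\}$, and $m\ge1/\Lambda$ on $\{d\le(1-\delta/2)R\}$;
\item[(ii)] $0\le e\le\Lambda m$, and $\int_\Omega e\,\dif y=o(R)$ as $R\to0$;
\item[(iii)] every set of finite perimeter $G\subset\{d\ge(1-\delta)R\}$ satisfies
$$\int_G\big(F(\nabla m)+nm-e\big)\dif y\le\int_{\partial^*G}mF(\nu_G)\,\dif\Hn .$$
\end{itemize}
\end{definition}

We shall build such functions from the $C^1$ kernel
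$$K_R(y)=R^{-n}\big(1-|y|^2/R^2\big)_+^2 .$$

\begin{lemma}\label{trace}
Let $F$ be even. There is $\delta\in(0,\frac12]$, depending only on $W$, such that
$$\int_G|z\cdot\nabla K_R|\,\dif y\le\int_{\partial^*G}K_R\,F(\nu_G)\,\dif\Hn$$
for all $z\in W$, all $R>0$, and all sets $G$ of finite perimeter which are disjoint from $B_{(1-\delta)R}(0)$.
\end{lemma}

\begin{proof}
Choose $\alpha,\beta>0$ with $\overline B_\alpha\subset W\subset\overline B_\beta$, and put $\kappa=4\beta^2/\alpha$. Take $\delta$ so small that $(1-\delta)^n\ge\frac12$ and $\kappa\delta\le\alpha/16$. We construct a Lipschitz field $V$ on the shell $1-\delta\le|y|\le1$ such that
\begin{equation}\label{V}
V\in W,\qquad\Div V\le0,\qquad V\cdot y\ge|z\cdot y|\ \text{ for } |y|=1.
\end{equation}

Write $p=y/|y|$ and $V_0=vp$, where $v=\frac\alpha2|y|^{-n}\in[\frac\alpha2,\alpha]$. Then $V_0\in W$ and $\Div V_0=0$. Let $\chi(t)=\min\{1,16t_+/\alpha\}$, and set
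$$\theta_\pm=\chi\big({\pm z}\cdot y-\kappa(1-|y|)\big),\qquad V=\theta_+z-\theta_-z+(1-\theta_+-\theta_-)V_0 .$$
At each point at most one of $\theta_\pm$ is nonzero. Since $W=-W$, it follows that $V\in W$.

Almost everywhere,
$$\Div V=\nabla\theta_+\cdot(z-V_0)+\nabla\theta_-\cdot(-z-V_0).$$
Where $0<\theta_+<1$ we have $0<z\cdot y<\alpha/8$, hence $0<z\cdot p\le\alpha/4$. There $\nabla\theta_+$ is a positive multiple of $z+\kappa p$, and
$$(z+\kappa p)\cdot(z-V_0)=|z|^2-v\,z\cdot p+\kappa(z\cdot p-v)\le\beta^2-\kappa\alpha/4=0.$$
The term with $\theta_-$ is treated by replacing $z$ with $-z$. Thus $\Div V\le0$.

Let $|y|=1$. If $|z\cdot y|\ge\alpha/16$, then $V\cdot y=|z\cdot y|$. Otherwise $V\cdot y$ is a convex combination of $|z\cdot y|$ and $\alpha/2$. This proves \eqref{V}.

For $s<R$, the set $G\cap B_s$ lies in the shell $(1-\delta)s\le|y|\le s$. We apply the divergence theorem to $V(y/s)$ on this set and use $-V\in W$. For almost every $s$ we obtain
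$$\int_{G\cap\partial B_s}|z\cdot p|\,\dif\Hn\le\int_{\partial^*G\cap B_s}F(\nu_G)\,\dif\Hn .$$
Writing $K_R(y)=k(|y|)$, we multiply by $-k'(s)\ge0$ and integrate over $(0,R)$.
\end{proof}

\begin{proposition}\label{colA}
Let $F$ be even and let $E$ have an anisotropic mean curvature $H\ge n$. Then the open set $\Omega$ of Lemma \ref{dens} admits collar functions.
\end{proposition}

\begin{proof}
Let $\delta$ be given by Lemma \ref{trace}, and define
$$m(y)=\int K_R(x-y)F(\nu(x))\,\dif\mu(x).$$
Choose a Borel function $a(y)\in\partial F(\nabla m(y))$, and put
$$e(y)=\|H\|_\infty\int K_R(x-y)\big(F(\nu(x))-a(y)\cdot\nu(x)\big)\dif\mu(x).$$
Because $W=-W$, we have $|a\cdot\nu|\le F(\nu)$. Therefore $0\le e\le2\|H\|_\infty m$.

Proof of (i). The first assertion holds because $\spt\mu=\partial\Omega$. For the second, apply \eqref{lower} to the ball of radius $\delta R/4$ about a point of $\partial\Omega$ nearest to $y$.

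Proof of (iii). Fix $y$, and use \eqref{fv} with $X(x)=K_R(x-y)\,a(y)$. Here $a(y)$ is a constant vector, so no regularity of $a$ is needed. Since $a\cdot\nabla m=F(\nabla m)$, we get
$$F(\nabla m)+\int HK_R(x-y)\,a\cdot\nu\,\dif\mu=-\int(a\cdot\nu)\,z\cdot\nabla K_R(x-y)\,\dif\mu .$$
On the left we use
$$H\,a\cdot\nu=HF(\nu)-H\big(F(\nu)-a\cdot\nu\big)\ge nF(\nu)-\|H\|_\infty\big(F(\nu)-a\cdot\nu\big),$$
and on the right we use $|a\cdot\nu|\le F(\nu)$. The result is
\begin{equation}\label{point}
F(\nabla m(y))+nm(y)-e(y)\le\int F(\nu(x))\,|z(x)\cdot\nabla K_R(x-y)|\,\dif\mu(x).
\end{equation}
Let $G$ be as in (iii). It is disjoint from $B_{(1-\delta)R}(x)$ for every $x\in\partial\Omega$. We integrate \eqref{point} over $y\in G$ and apply Lemma \ref{trace}, centred at $x$ and with $z=z(x)$, for $\mu$-almost every $x$. By Fubini's theorem this is (iii).

Proof of (ii). The substitution $y=x-Rw$ gives
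$$\frac1R\int_\Omega e\,\dif y=\|H\|_\infty\int I_R(x)\,\dif\mu(x),$$
where
$$I_R(x)=\int K_1(w)\,1_\Omega(x-Rw)\,\big(F(\nu(x))-a(x-Rw)\cdot\nu(x)\big)\dif w .$$
The functions $I_R$ are uniformly bounded, so it suffices to show that $I_R\to0$ almost everywhere.

Let $x\in\partial^*\Omega$ be a Lebesgue point of $F(\nu)$, and write $\nu=\nu(x)$. The blow-ups of the measure $F(\nu)\mu$ at $x$ converge to a positive multiple of $\Hn|_{\nu^\perp}$. Hence $w\mapsto m_R(x-Rw)$ converges, together with its gradient, to a positive multiple of $(1-(w\cdot\nu)^2)_+^{2+n/2}$. For $0<w\cdot\nu<1$ it follows that $R\nabla m_R(x-Rw)$ tends to a positive multiple of $\nu$. So every limit point of $a(x-Rw)$ lies in $\partial F(\nu)$, and $a(x-Rw)\cdot\nu\to F(\nu)$. Finally, $1_\Omega(x-Rw)$ tends in $L^1_{\rm loc}$ to the indicator function of $\{w\cdot\nu>0\}$. Thus $I_R(x)\to0$.
\end{proof}

\begin{proposition}\label{colB}
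Let $F$ be any integrand, and let $\Omega$ be a bounded open set with Lipschitz boundary which has an anisotropic mean curvature $H\ge n$. Then $\Omega$ admits collar functions.
\end{proposition}

\begin{proof}
Write $\Omega^c=\R^{n+1}\setminus\Omega$ and $N_R=\{\dist(\cdot,\partial\Omega)<R\}$. Cover $\partial\Omega$ by finitely many open cylinders $Z_i$. In each of them, after a rotation, $\Omega=\{y_{n+1}<u(y')\}$ with $u$ Lipschitz. Let $\pi_i(y)=(y',u(y'))$, and put $\zeta_i=z\circ\pi_i$ and $H_i=H\circ\pi_i$.

Use \eqref{fv} with a vertical field which equals $(0,\varphi(y'))$ near the graph. This shows that the horizontal part $\zeta_i'$ of $\zeta_i$ has distributional divergence $H_i$ in the variables $y'$. In the coordinates $(y',y_{n+1}-u(y'))$, an integration by parts then gives
$$\Div(1_{\Omega^c}\zeta_i)=H_i1_{\Omega^c}+(z\cdot\nu)\mu=H_i1_{\Omega^c}+F(\nu)\mu\quad\text{in } Z_i.$$
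Choose nonnegative $\chi_i\in C_c^\infty(Z_i)$ with $\sum\chi_i=1$ near $\partial\Omega$, and let
$$Y=1_{\Omega^c}\sum\chi_i\zeta_i,\qquad q=\sum\nabla\chi_i\cdot\zeta_i .$$
In a fixed neighbourhood of $\partial\Omega$ we have
\begin{equation}\label{Y}
Y\in 1_{\Omega^c}W,\qquad\Div Y\ge F(\nu)\mu+(n-|q|)1_{\Omega^c}.
\end{equation}

We claim that $\int_{N_R}|q|\,\dif y=o(R)$. Near $\partial\Omega$,
$$q=\sum_{i,j}\chi_j\nabla\chi_i\cdot(z\circ\pi_i-z\circ\pi_j).$$
If $z$ is replaced by a continuous field $\tilde z$ on $\partial\Omega$, this expression tends to $0$ uniformly as $y$ approaches $\partial\Omega$. The replacement changes its integral over $N_R$ by at most $CR\|z-\tilde z\|_{L^1(\mu)}$. Since $|N_R|\le CR$, the claim follows.

Now let $\tilde K=K_R/R$, whose integral does not depend on $R$, and define
$$m=\tilde K*1_{\Omega^c},\qquad e=\tilde K*\big(|q|1_{\Omega^c\cap N_R}\big),\qquad A=\tilde K*Y,\qquad\delta=\tfrac12 .$$
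Property (i) follows from the exterior cone condition, and (ii) follows from the claim. We have $\nabla m=\tilde K*(\nu\mu)$, so $F(\nabla m)\le\tilde K*(F(\nu)\mu)$ by convexity. For small $R$, \eqref{Y} therefore gives
$$A\in mW,\qquad \Div A\ge F(\nabla m)+nm-e\quad\text{in }\Omega.$$
The divergence theorem for $A$ on $G$ yields (iii).
\end{proof}

\section{Approximation from inside}

Let $F$ be smooth elliptic, $U$ an open set, and $\gamma$ a function on $\partial U$. We say that \emph{$U$ has mean curvature at least $\gamma$ in the barrier sense} if
$$\Div\big(\nabla F(\nabla\varphi)\big)(x)\ge\gamma(x)$$
whenever $x\in\partial U$ and $\varphi$ is smooth near $x$, with $\varphi(x)=0$, $\nabla\varphi(x)\ne0$, and $\{\varphi<0\}\subset U$ near $x$.

\begin{proposition}\label{approx}
Let $F$ be any integrand. Let $\Omega$ be a bounded open set of finite perimeter with $\Hn(\partial\Omega\setminus\partial^*\Omega)=0$, which admits collar functions with constants $\delta$ and $\Lambda$. For each $\eta\in(0,1)$ there are a smooth elliptic integrand $\tilde F$, an open set $U$ of finite perimeter and a closed set $\Sigma\subset\partial U$ such that:
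\begin{itemize}
\item[(a)] $F\le\tilde F\le(1+\eta)F$ and $\{d>\eta\}\subset U\Subset\Omega$;
\item[(b)] $P_{\tilde F}(U)\le P_F(\Omega)+\eta$, $\ \Hn(\partial U\setminus\partial^*U)=0$, and $\Hn(\Sigma)\le\eta$;
\item[(c)] with respect to $\tilde F$, the set $U$ has mean curvature at least $\gamma$ in the barrier sense, where $\gamma=n-\eta$ on $\partial U\setminus\Sigma$ and $\gamma=-\Lambda$ on $\Sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $h=n-\eta$ and $\tau=\eta/2$. By Theorem \ref{Sch} there is an open set $\Omega'$ with $\{d>\tau\}\subset\Omega'\Subset\Omega$ and
\begin{equation}\label{prime}
P_F(\Omega')+n|\Omega\setminus\Omega'|\le P_F(\Omega)+\eta/2 .
\end{equation}
Choose $r>0$ with $2rW\subset B_\tau$, and $L>\max\{n,(n+1)/r\}$. Let $\varepsilon\in(0,\tau/2)$ be small, in particular so small that $\Omega'\subset\{d>\varepsilon\}$. Define
$$g=\begin{cases}-\Lambda&\text{on }\{d\le\varepsilon\},\\ h&\text{on }\{\varepsilon<d\le\tau\},\\ L&\text{on }\{d>\tau\}.\end{cases}$$

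Take smooth elliptic integrands $F_k$ with $F\le F_k\le(1+1/k)F$, and let $W_k$ be their Wulff shapes. Let $G_k$ minimize $P_{F_k}(G)-\int_Gg$ among all sets $G\subset\{d\ge\varepsilon/2\}$. Along a subsequence, $G_k$ converges in $L^1$ to a set $G$, which minimizes $P_F(G)-\int_Gg$ in the same class. We combine Definition \ref{collar}(iii) with \eqref{inw} for $\psi=m$. This gives
\begin{equation}\label{key}
\int_G(nm_R-e_R)\,\dif y\le\int_Gg\,m_R\,\dif y\qquad\text{whenever } G\subset\{d\ge(1-\delta)R\}.
\end{equation}

{\it Step 1. The constraint is not active.} Let $d_0\ge\varepsilon/2$ be the essential infimum of $d$ on $G$, and suppose that $d_0<\varepsilon$. Choose $R$ with $d_0<R\le\min\{\varepsilon,d_0/(1-\delta)\}$. Then \eqref{key} applies, and $g=-\Lambda$ on $G\cap\{m_R>0\}$. Since $e_R\le\Lambda m_R$, we find $\int_Gm_R\le0$. But $m_R>0$ on $G\cap\{d<R\}$, which has positive measure. This contradiction shows that $G\subset\{d\ge\varepsilon\}$ up to a null set.

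The estimate \eqref{voldens} holds for $G_k$ uniformly in $k$, and $|G_k\cap\{d<\varepsilon\}|\to0$. So for large $k$ the support of $1_{G_k}$ lies in $\{d>3\varepsilon/4\}$. Thus $G_k$ is minimizing for all perturbations near its support. Let $U_k$ be its open representative, for which $\Hn(\partial U_k\setminus\partial^*U_k)=0$, and put
$$\Sigma_k=\partial U_k\cap\{d\le\varepsilon\}.$$

{\it Step 2. The set $\Sigma_k$ is small.} By Step 1 we may use \eqref{key} with $R=\varepsilon/(1-\delta)<\tau$. Since $g\le h$ on $\{d<R\}$, we obtain
$$\eta\int_Gm_R\,\dif y\le\int_\Omega e_R\,\dif y=o(\varepsilon).$$
Now $(1+\delta/2)\varepsilon\le(1-\delta/2)R$, so Definition \ref{collar}(i) gives
$$\big|G\cap\{d\le(1+\delta/2)\varepsilon\}\big|=o(\varepsilon)\qquad(\varepsilon\to0).$$
Apply \eqref{inw} to $F_k$ and $G_k$, with a function $0\le\psi\le1$ which equals $1$ on $\{d\le\varepsilon\}$, vanishes on $\{d\ge(1+\delta/2)\varepsilon\}$, and satisfies $|\nabla\psi|\le2/(\delta\varepsilon)$. It follows that
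$$\limsup_{k\to\infty}\Hn(\Sigma_k)\le\frac C\varepsilon\big|G\cap\{d\le(1+\delta/2)\varepsilon\}\big|,$$
with $C$ independent of $\varepsilon$. We fix $\varepsilon$ so that the right side is less than $\eta$. We then take $k$ large, and set $\tilde F=F_k$, $U=U_k$ and $\Sigma=\Sigma_k$.

{\it Step 3. Proof of (a) and (b).} Let $d(y)>\eta$ and $D=y+rW_k$. Then $D\subset\{d>\tau\}$. The field $(x-y)/r$ takes values in $W_k$ on $D$, so the divergence theorem gives
$$P_{\tilde F}(D)=\frac{n+1}r|D|,\qquad P_{\tilde F}(D\cap U)\ge\frac{n+1}r|D\cap U|.$$
By minimality and the submodularity of $P_{\tilde F}$,
$$L|D\setminus U|\le P_{\tilde F}(U\cup D)-P_{\tilde F}(U)\le P_{\tilde F}(D)-P_{\tilde F}(D\cap U)\le\frac{n+1}r|D\setminus U|.$$
Hence $|D\setminus U|=0$ and $y\in U$. This proves (a).

We have $g\ge0$ on $\Omega'$ and $g\le n$ outside $\Omega'$. Comparison of $U$ with $\Omega'$ therefore gives $P_{\tilde F}(U)\le P_{\tilde F}(\Omega')+n|\Omega\setminus\Omega'|$. For large $k$, (b) follows from \eqref{prime}.

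{\it Step 4. Proof of (c).} Suppose that the barrier inequality fails for some $x\in\partial U$ and some $\varphi$. Replace $\varphi$ by $\varphi+|y-x|^4$, and put $\xi=\nabla\tilde F(\nabla\varphi)$. Near $x$ we have $g\ge\gamma(x)$. So on a small closed ball $\overline B$ about $x$ we have $\Div\xi<g$, and $\{\varphi\le0\}\cap\partial B\subset U$.

For small $s>0$, the set $D=\{\varphi<s\}\cap B$ is a neighbourhood of $x$ with $D\setminus U\Subset B$. In particular $|D\setminus U|>0$. The field $\xi$ takes values in $W_k$, and $\xi\cdot\nu_D=\tilde F(\nu_D)$ on $\partial D\cap B$. Hence
$$P_{\tilde F}(U\cup D)-P_{\tilde F}(U)\le P_{\tilde F}(D)-P_{\tilde F}(D\cap U)\le\int_{D\setminus U}\Div\xi<\int_{D\setminus U}g,$$
which contradicts the minimality of $U$.
\end{proof}

\section{An integral inequality for sets of finite perimeter}

We first adapt the integration formula of \cite{MR,HLMG} to lower bounds in the barrier sense. Let $F$ be smooth elliptic, and let $F^*(x)=\inf\{t>0\mid x\in tW\}$. For a bounded open set $U$ of finite perimeter, define
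$$f(y)=\min\{F^*(x-y)\mid x\notin U\}.$$
For $x\in\partial^*U$ put $z(x)=\nabla F(\nu(x))$ and
$$c(x)=\sup\big(\{0\}\cup\{t>0\mid x-tz(x)+t\Int W\subset U\}\big).$$
The sets $x-tz(x)+t\Int W$ increase with $t$. Thus $f(x-tz(x))=t$ for $0<t\le c(x)$.

\begin{lemma}\label{MRlem}
Let $F$ and $U$ be as above, with $\Hn(\partial U\setminus\partial^*U)=0$. Suppose that $U$ has mean curvature at least $\gamma$ in the barrier sense, where $\gamma$ is bounded and Borel. Then for every Borel set $A\subset U$,
$$|A|\le\int_{\partial^*U}F(\nu)\int_0^{c(x)}1_A\big(x-tz(x)\big)\Big(1-\frac{t\gamma(x)}n\Big)_+^n\dif t\,\dif\Hn(x).$$
\end{lemma}

\begin{proof}
The function $f$ is locally semiconcave in $U$. At a point $y$ of differentiability, the minimum defining $f(y)$ is attained at a unique point $\pi(y)\in\partial U$, and
$$F(-\nabla f)=1,\qquad\pi(y)=y+f(y)\xi(y),\qquad\text{where }\xi=\nabla F(-\nabla f).$$
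By Alexandrov's theorem there is a set $U'$ of full measure in $U$ at whose points $f$ has a second order expansion and $\nabla f$ is differentiable relative to its domain.

Fix $y\in U'$. Write $t=f(y)$, $x=\pi(y)$, $p=-\nabla f(y)$ and $T=p^\perp$. The map $D\xi=-\nabla^2F(p)\nabla^2f$ takes values in $T$, and its restriction to $T$ has real eigenvalues $\kappa_1,\dots,\kappa_n$. Since $f\le F^*(x-\cdot)$ with equality at $y$, we have $1+t\kappa_i\ge0$.

Let $Q$ be the second order Taylor polynomial of $f$ at $y$, minus $s|\cdot-y|^2$ with $s>0$. Near $y$, the smooth hypersurface $S=\{Q=t\}$ lies in $\{f\ge t\}$. Its anisotropic principal curvatures at $y$, for the normal $\nu_S=-\nabla Q/|\nabla Q|$, are numbers $\kappa_i^s>\kappa_i$ which tend to $\kappa_i$ as $s\to0$. Consider the map
$$(y',t')\mapsto y'+t'\,\nabla F(\nu_S(y')),\qquad y'\in S.$$
It is a local diffeomorphism at $(y,t)$, because $1+t\kappa^s_i>0$, and it sends the points with $0\le t'<t$ into $U$. So the parallel hypersurface $t'=t$ touches $\partial U$ at $x$ from inside. It has the same normals as $S$, and its anisotropic principal curvatures at $x$ are $\kappa_i^s/(1+t\kappa_i^s)$. Their sum is therefore at least $\gamma(x)$.

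Each of these terms is less than $1/t$, and it tends to $-\infty$ as $s\to0$ if $1+t\kappa_i=0$. We conclude that
$$1+t\kappa_i>0,\qquad\sum_i\frac{\kappa_i}{1+t\kappa_i}\ge\gamma(x).$$
By the inequality between the arithmetic and geometric means,
\begin{equation}\label{amgm}
\prod_i\frac1{1+t\kappa_i}=\prod_i\Big(1-\frac{t\kappa_i}{1+t\kappa_i}\Big)\le\Big(1-\frac{t\gamma(x)}n\Big)_+^n .
\end{equation}

Now consider $\Phi=(\pi,f)\colon U'\to\partial U\times\R$. Differentiating $F(-\nabla f)=1$ gives $\nabla^2f\,\xi=0$. Hence $D\Phi\,\xi=(0,-1)$, while $D\Phi\,v=(v+tD\xi\,v,0)$ for $v\in T$. Since $\xi\cdot p/|p|=F(p/|p|)$, the Jacobian of $\Phi$ is
$$J\Phi=\frac{\prod_i(1+t\kappa_i)}{F(p/|p|)}>0 .$$
The set $U'$ is a countable union of sets on which $\Phi$ is Lipschitz, so the area formula applies \cite[3.1.8, 3.2.5]{Fe}. As $(\partial U\setminus\partial^*U)\times\R$ is $\mathcal H^{n+1}$-null, we have $\pi(y)\in\partial^*U$ for almost every $y$.

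For such $y$, the body $y+t\Int W\subset U$ touches $\partial U$ at $x$. So $\nu(x)=p/|p|$, $y=x-tz(x)$ and $t\le c(x)$. In particular $\Phi$ is injective on these points. The lemma follows from the area formula and \eqref{amgm}.
\end{proof}

The next theorem is an inequality of Heintze--Karcher type.

\begin{theorem}\label{HK}
Let $F$ be an integrand, and let $E$ be a set of finite perimeter with $0<|E|<\infty$ which satisfies (A) or (B). If $E$ has an anisotropic mean curvature $H\ge n$, then
\begin{equation}\label{ineq}
P_F(E)\ge(n+1)|E| .
\end{equation}
Equality holds if and only if $E$ has the form \eqref{union} with $\rho=1$.
\end{theorem}

\begin{proof}
By Lemma \ref{dens} and Propositions \ref{colA} and \ref{colB}, we may replace $E$ by an open set $\Omega$ to which Proposition \ref{approx} applies. Taking $\eta=1/j$, we obtain integrands $F_j$ with Wulff shapes $W\subset W_j\subset(1+1/j)W$, and open sets $U_j$. Every compact subset of $\Omega$ lies in $U_j$ for large $j$.

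Let $f_j,z_j,c_j$ be the associated functions, and let $\mu_j=F_j(\nu)\Hn|_{\partial^*U_j}$. The total mass of $\mu_j$ is at most $P_F(\Omega)+1/j$. The functions $c_j$ are uniformly bounded, and $\Lambda$ does not depend on $j$. So Lemma \ref{MRlem} gives
\begin{equation}\label{master}
|A|\le\int\!\!\int_0^{c_j(x)}1_A\big(x-tz_j(x)\big)(1-t)_+^n\,\dif t\,\dif\mu_j(x)+o(1)
\end{equation}
as $j\to\infty$, uniformly over Borel sets $A\subset U_j$. The choice $A=U_j$ proves \eqref{ineq}.

If $E$ has the form \eqref{union} with $\rho=1$, then equality holds, because $P_F(W)=(n+1)|W|$. Conversely, assume equality. For $0<s\le1$ define the compact set
$$C_s=\{y\mid y+s\Int W\subset\Omega\}.$$

We first show that $\Omega\subset C_1+W$. Fix $s<1$. From \eqref{master},
$$(n+1)|U_j|\le P_F(\Omega)-(1-s)^{n+1}\mu_j(\{c_j<s\})+o(1),$$
and therefore $\mu_j(\{c_j<s\})\to0$. Let $j$ be so large that $sW_j\subset W$, and suppose that $c_j(x)\ge s$. For $s\le t\le c_j(x)$ we have $x-tz_j(x)\in C_s$. For $0<t<s$ we have
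$$x-tz_j(x)=\big(x-sz_j(x)\big)+(s-t)z_j(x)\in C_s+W.$$
So when $A=U_j\setminus(C_s+W)$, only points with $c_j(x)<s$ contribute to \eqref{master}. Thus the open set $\Omega\setminus(C_s+W)$ is null, hence empty. Letting $s\to1$ and using compactness, we obtain $\Omega\subset C_1+W$.

Next we count the points of $C_1$. Let $y_1,\dots,y_N\in C_1$ be distinct. Take $t'<1$ so close to $1$ that the sets $y_i+(1-t')W$ are disjoint, and let $0<t<t'$. For large $j$, the sets $y_i+(1-t')W+tW_j$ lie in a fixed compact subset of $\Omega$, hence in $U_j$. So $f_j\ge t$ on each $y_i+(1-t')W$. We apply \eqref{master} to $A=\{f_j\ge t\}$ and let $j\to\infty$, which gives
$$N(1-t')^{n+1}|W|\le\frac{(1-t)^{n+1}}{n+1}P_F(\Omega)=(1-t)^{n+1}|\Omega| .$$
Letting $t\to t'$, we find $N|W|\le|\Omega|$.

Hence $C_1=\{y_1,\dots,y_N\}$ is finite, and
$$|\Omega|\le|C_1+W|\le N|W|\le|\Omega| .$$
So the bodies $y_i+W$ have disjoint interiors, and their union is $\Omega$ up to a null set. Moreover $P_F(\Omega)=(n+1)|\Omega|=NP_F(W)$. This forces $\Hn$-almost every boundary point of each body to belong to $\partial^*\Omega$. On the other hand, $\Omega$ has density $1$ at $\Hn$-almost every point common to two of the bodies. These common points therefore form an $\Hn$-null set.
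\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{higher}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be critical. By Lemma \ref{crit}, it has a constant anisotropic mean curvature $\lambda>0$. After a dilation we may assume that $\lambda=n$, and the same lemma then gives $P_F(E)=(n+1)|E|$. By Theorem \ref{HK}, $E$ has the form \eqref{union}.

Conversely, let $E$ have the form \eqref{union}. Then $\mu$ is the sum of the perimeter measures of the bodies $y_i+\rho W$. On the boundary of the $i$-th body put $z=(x-y_i)/\rho$, so that $z\in\partial F(\nu)$ almost everywhere. For smooth $X$,
$$\Div\big(z\Div X-DX\,z\big)=\frac n\rho\Div X .$$
The divergence theorem on each body gives \eqref{fv} with $H=n/\rho$. By Lemma \ref{crit}, $E$ is critical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
After a dilation we may assume that $H^F_r=1$. The eigenvalues of $\dif z$ lie in the closure of the $r$-th G{\aa}rding cone, so Maclaurin's inequalities (see \cite{G,MR}) give
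$$H^F_1\ge1,\qquad H^F_{r-1}\ge1\qquad\text{almost everywhere.}$$

Stokes' theorem holds on $M$ for forms built from Lipschitz maps and their differentials. We apply it first to the $(n-1)$-form $\det(X,z,\dif x,\dots,\dif x)$, where $X\in C^1_c$. This gives
$$\int_Mz\cdot LX\,\dif\Hn=\int_MnH^F_1\,X\cdot\nu\,\dif\Hn .$$
Thus $nH_1^F\ge n$ is an anisotropic mean curvature of $\Omega$.

We apply it next to $\det(x,z,\dif z,\dots,\dif z,\dif x,\dots,\dif x)$, with $r-1$ entries $\dif z$ and $n-r$ entries $\dif x$. This gives the Minkowski formula, which in the smooth case is due to He and Li \cite{HL}:
$$\int_MH^F_{r-1}F(\nu)\,\dif\Hn=\int_MH^F_r\,x\cdot\nu\,\dif\Hn=(n+1)|\Omega| .$$
Hence $P_F(\Omega)\le(n+1)|\Omega|$, and equality holds in Theorem \ref{HK}. So $\overline\Omega$ is a finite union of translates of $W$ whose pairwise intersections are closed and $\Hn$-null. A closed $\Hn$-null set cannot disconnect the connected open set $\Omega$. Therefore there is only one translate.
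\end{proof}

\end{document}
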